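# Breaking the ln 4 barrier for Steiner tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for the Steiner tree problem in general graphs with approximation ratio $\ln 4-\frac1{384}+\varepsilon$. This is the first improvement on the ratio $\ln 4+\varepsilon$ of Byrka, Grandoni, Rothvoß and Sanità (2010). The guarantee holds against the hypergraphic LP relaxation, whose integrality gap is therefore also strictly smaller than $\ln 4$. The algorithm is a local search that leaves parts of its witness tree undecided until they are first affected by a move. The analysis rests on an exchange lemma, proved by uncrossing, that works without knowing the undecided parts.

## 1. Introduction

In the Steiner tree problem we are given a connected graph $G$ with nonnegative edge costs and a set $R$ of $n\ge2$ terminals. For $Q\subseteq R$, let $\mathrm{st}(Q)$ be the minimum cost of a tree containing $Q$. The goal is to find a tree containing $R$ of cost $\mathrm{opt}=\mathrm{st}(R)$.

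Let $\rho(X)=\max(|X|-1,0)$. Let $\mathcal P$ be the set of vectors $x\ge0$, indexed by the sets $Q\subseteq R$ with $|Q|\ge2$, that satisfy

$$\sum_Q x_Q\,\rho(Q)=\rho(R),\qquad \sum_Q x_Q\,\rho(Q\cap A)\le\rho(A)\quad\text{for all }A\subseteq R.$$

The *hypergraphic relaxation* is

$$\mathrm{LP}=\min_{x\in\mathcal P}\ \sum_Q x_Q\,\mathrm{st}(Q)\ \le\ \mathrm{opt}.$$

This is Warme's subtour formulation [W]. It is usually written with the cost of a cheapest full component on $Q$ in place of $\mathrm{st}(Q)$. That cost is at least $\mathrm{st}(Q)$, so our bounds apply to the usual form too. By Polzin and Vahdati Daneshmand [PV] and Chakrabarty, Könemann and Pritchard [CKP], the subtour, directed component and partition relaxations all have the same value.

### Previous results

A line of work beginning with Zelikovsky [Z] led to the ratio $1.55$ of Robins and Zelikovsky [RZ]. Byrka, Grandoni, Rothvoß and Sanità [BGRS] then obtained $\ln4+\varepsilon$, where $\ln 4\approx1.3863$. Ratios below $96/95$ are NP-hard to achieve [CC].

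The integrality gap of the hypergraphic relaxation was bounded by $\sqrt3$ in [CKP], by $1.55$ in [BGRS], and by $\ln4$ by Goemans, Olver, Rothvoß and Zenklusen [GORZ]. Traub and Zenklusen [TZ] recovered both $\ln 4$ bounds by local search.

Both bounds have remained the best known (see [PT, Sub]). Better ones were known for special classes, such as $73/60$ for quasi-bipartite instances [BGRS, GORZ] and $991/732$ for Steiner-claw-free instances [HJS].

### New result

**Theorem 1.** Let $\alpha=\ln4-\frac1{384}<1.3837$.

1. For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm finds a Steiner tree of cost at most $(\alpha+\varepsilon)\,\mathrm{LP}\le(\alpha+\varepsilon)\,\mathrm{opt}$.
2. Every instance satisfies $\mathrm{opt}\le\alpha\,\mathrm{LP}$.

The numerical gain is small, and we do not claim that $\alpha$ is tight. The theorem shows that $\ln4$ is neither the approximation threshold nor the integrality gap.

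### The idea

We use the witness trees of [BGRS], the harmonic potential of [GORZ] and the local search framework of [TZ]. In that framework a component is a binary tree in which each internal node points to a random child. The pointers define a spanning tree of *links* on the terminals. An edge needed by $j$ links is charged $H(j)=1+\frac12+\dots+\frac1j$ times its cost, and the expected value of this factor is at most $\ln4$. A move adds a component and deletes links that have become redundant.

Choosing the pointers in advance is wasteful. If the link of one child of a node $u$ is deleted, two edges on that side merge into one longer edge. It then pays for $u$ to point to the other side. The obstacle is that a single move may delete the links of both children, which cancels the gain.

We therefore leave the pointers of $u$ and of both its children undecided. The exchange lemma of Section 2 determines which terminals this piece of the tree must separate *before* the three pointers are drawn. We can then average over their eight settings. Section 4 shows that the settings with a harmful double deletion are paid for by the others.

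Apart from textbook facts, the proof uses only the theorem of Borchers and Du stated in Section 5.

## 2. An exchange lemma for undecided trees

Let $J$ be a tree on a set $X$, and let $\emptyset\ne S\subseteq X$. A set $B$ of edges *separates* $S$ if each component of $J-B$ contains exactly one vertex of $S$. In that case $|B|=\rho(S)$. For real edge weights $w$, possibly negative, define

$$g_{J,w}(S)=\max\{w(B): B\text{ separates }S\}.$$

In particular $g_{J,w}(X)=w(J)$.

**Lemma 2.** There are $\lambda\in\mathbb R$ and $y\ge0$ such that, for all nonempty $S\subseteq X$,

$$g_{J,w}(S)=\lambda\rho(S)-\sum_{\emptyset\neq A\subseteq X}y_A\,\rho(S\cap A).\tag{1}$$

*Proof.* A set $B$ separates $S$ exactly when its complement is a spanning tree of the multigraph $J/S$ obtained by identifying the vertices of $S$. So an optimal $B$ consists of the edges rejected by Kruskal's algorithm on $J/S$.

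Let $\theta_1<\dots<\theta_m$ be the distinct weights. Let $\pi_i$ be the partition of $X$ into the components formed by the edges of $J$ of weight at most $\theta_i$. Kruskal's algorithm rejects exactly $\sum_{A\in\pi_i}\rho(S\cap A)$ of these edges. Hence

$$w(B)=\theta_m\rho(S)-\sum_{i<m}(\theta_{i+1}-\theta_i)\sum_{A\in\pi_i}\rho(S\cap A).\qquad\square$$

**Lemma 3.** Let $\bar g$ be the average of the functions $g_{J_\sigma,w_\sigma}$ over a finite family of weighted spanning trees on $X$. Then there is a single weighted spanning tree $(J,w)$ on $X$ with $g_{J,w}\le\bar g$ and $w(J)=\bar g(X)$.

*Proof.* By Lemma 2, $\bar g$ has the form (1) for some $\lambda$ and $y^0\ge0$. Keep $\lambda$ fixed and write $f_y$ for the right side of (1). Consider all $y\ge0$ with

$$\textstyle\sum_Ay_A=\sum_Ay^0_A,\qquad f_y\le\bar g,\qquad f_y(X)=\bar g(X).$$

This set is nonempty and compact. Choose $y$ in it maximizing $\sum_Ay_A|A|^2$.

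We claim that the support of $y$ is laminar. Suppose it contains intersecting sets $A,A'$, neither containing the other. For every $S$,

$$\rho(S\cap A)+\rho(S\cap A')\le\rho(S\cap A\cap A')+\rho(S\cap(A\cup A')),$$

with equality for $S=X$. Decrease $y_A,y_{A'}$ and increase $y_{A\cap A'},y_{A\cup A'}$ by the same small amount. This preserves all the constraints and increases the objective, a contradiction.

By laminarity, there is a spanning tree $J$ on $X$ in which each set of the support induces a subtree. Put

$$w(st)=\lambda-\sum_{A\ni s,t}y_A.$$

Then $w(J)=f_y(X)=\bar g(X)$. If $B$ separates $S$, it contains at least $\rho(S\cap A)$ edges of the subtree induced by each support set $A$. Thus $w(B)\le f_y(S)\le\bar g(S)$. $\square$

A family $(X_i)$ of subsets of $R$ is a *hypertree* on $R$ if the bipartite incidence graph between $R$ and the indices $i$ is a tree. The next lemma extends the bridge lemma of [BGRS] to trees that are only partly decided.

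**Lemma 4 (exchange lemma).** Let $(X_i)$ be a hypertree on $R$ with all $|X_i|\ge2$. For each $i$, let $\bar g_i$ be the average of $g_{J,w}$ over some finite family of weighted spanning trees on $X_i$. Then for each nonempty $Q\subseteq R$ there are nonempty sets $S_i(Q)\subseteq X_i$ with the following properties.

(a) $\sum_i\rho(S_i(Q))=\rho(Q)$.

(b) For each $i$, let $F_i$ be any forest on $X_i$ with exactly one vertex of $S_i(Q)$ in each component. Then the forests $F_i$, together with any spanning tree on $Q$, form a spanning tree on $R$.

(c) For every $x\in\mathcal P$,
$$\sum_Qx_Q\sum_i\bar g_i(S_i(Q))\ge\sum_i\bar g_i(X_i).$$

*Proof.* Let $J_i$ be the weighted tree given by Lemma 3 for $\bar g_i$. The union of the $J_i$ is a weighted spanning tree $(J,w)$ on $R$.

Let $B_Q$ attain $g_{J,w}(Q)$, and direct each component of $J-B_Q$ towards its vertex in $Q$. Each $t\notin Q$ has one outgoing edge. Let $i(t)$ be the index of the tree $J_i$ containing it. Let $S_i(Q)$ consist of the vertices of $X_i$ with no outgoing edge in $J_i-B_Q$. Each component of $J_i-B_Q$ has exactly one such vertex. So $B_Q\cap J_i$ separates $S_i(Q)$ in $J_i$, and counting edges gives (a).

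For (b), take $t\notin Q$. The forest $F_{i(t)}$ connects $t$ to a vertex $t'\in S_{i(t)}(Q)$. We have $t'\ne t$, and either $t'\in Q$ or $i(t')\ne i(t)$. Iterating gives a walk $t,i(t),t',i(t'),\dots$ in the incidence tree that never backtracks. It must therefore end, and it can end only in $Q$. So the union in (b) is connected. By (a) it has $n-1$ edges.

For (c), we have

$$\sum_i\bar g_i(S_i(Q))\ge\sum_iw(B_Q\cap J_i)=g_{J,w}(Q).$$

By (1) and the constraints of $\mathcal P$,

$$\sum_Qx_Q\,g_{J,w}(Q)\ge g_{J,w}(R)=w(J)=\sum_i\bar g_i(X_i).\qquad\square$$

## 3. Configurations and their potential

### 3.1 Definitions

A *component* on $Q\subseteq R$, where $|Q|\ge2$, is a rooted tree whose leaves are the terminals of $Q$ and whose internal vertices each have two children. We call the internal vertices *nodes*. Each node is placed at a vertex of $G$, and the cost $c(e)$ of a tree edge is the distance in $G$ between its ends. Nodes and edges of different components are regarded as distinct objects.

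Suppose each node *points* to one of its children. The *path* of a vertex $v$ follows the pointers from $v$ down to a leaf $t(v)$. The *link* of a node with children $v_1,v_2$ is the pair $\{t(v_1),t(v_2)\}$. Its *route* is the tree path between these two leaves. By induction, the links of a component on $Q$ form a spanning tree on $Q$. We identify each node with its link.

A *gadget* $\Gamma$ consists of a node $z$, a node $u$ that is a child of $z$, and those children of $u$ that are nodes. The *head* $z$ points away from $u$. The other nodes of $\Gamma$ are *free*: their pointers are left undecided. A *version* of $\Gamma$ is a choice of these pointers.

The *legs* of $\Gamma$ are the edges between the children and the grandchildren of $u$. Let $L(\Gamma)$ be their total cost. A gadget with four nodes and legs $a,a',b,b'$ looks like this:

```
                z
              /   \
             u     (z points this way)
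           /   \
         v1     v2
        /  \   /  \
       a   a' b    b'
```

A *configuration* $\mathcal C$ consists of:

- a finite family of components;
- a set of *alive* nodes;
- pairwise disjoint gadgets, all of whose nodes are alive;
- a pointer for every node that is not free.

A *completion* $\omega$ chooses a version $\omega_\Gamma$ for each gadget. We require that in every completion the alive links form a spanning tree on $R$. Expectations over completions or versions are always uniform.

Let $W_\omega(e)$ be the set of alive nodes whose route contains $e$. With $H(0)=0$, the *potential* of $\mathcal C$ is

$$\Phi(\mathcal C)=\mathbb E_\omega\sum_e c(e)\,H(|W_\omega(e)|)\;-\;\frac1{96}\sum_\Gamma L(\Gamma).\tag{2}$$

### 3.2 What depends on the completion

The parent of a free node lies in the same gadget. Hence a non-free node never points to a free node. So the path of a non-free vertex contains no free node and does not depend on $\omega$. (Leaves count as non-free.)

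**Links.** The *exits* of a gadget $\Gamma$ are the non-free children of its free nodes. Since gadgets are disjoint, the exits are the grandchildren of $u$ and any children of $u$ that are leaves. Let $X_\Gamma$ consist of $t(z)$ and the terminals $t(v)$ for the exits $v$. In version $\sigma$, the links of $\Gamma$ form a spanning tree $J_\sigma$ on $X_\Gamma$.

An alive node outside all gadgets has a fixed link. We regard it as a *singleton* $\Gamma$ with one version, with $X_\Gamma$ the two ends of the link. Gadgets and singletons are together called *blocks*. Since the alive links form a spanning tree, the sets $X_\Gamma$ of all blocks form a hypertree on $R$.

**Witness sets.** The *tail* of a leg consists of the leg and the path of its lower end. A gadget *controls* its tails and the two edges from $u$ to its children. No edge is controlled by two gadgets.

To find $W_\omega(e)$, start at the upper end of $e$. Move to the parent as long as the current node points towards $e$, and collect the alive nodes visited. If $e$ is uncontrolled, this climb meets no free node, so $W_\omega(e)$ does not depend on $\omega$.

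If $\Gamma$ controls $e$, the climb stops at $z$ at the latest. So $W_\omega(e)$ consists of a fixed set of nodes outside $\Gamma$, together with a subset of $\Gamma$ that depends only on $\sigma=\omega_\Gamma$. Let $m_e$ be the size of the fixed set. Note that $m_e=0$ for the legs and for the two edges below $u$.

For a version $\sigma$ we use the following notation:

- $\ell$ is the child to which $u$ points, and $h$ is the other child;
- $p$ and $q$ are the legs along which $\ell$ and $h$ point, respectively;
- $\bar\sigma$ is $\sigma$ with the pointer of $u$ reversed.

| edge $e$ | $W_\omega(e)\cap\Gamma$ |
|---|---|
| $u\ell$ | $\{u,z\}$ |
| $uh$ | $\{u\}$ |
| in the tail of $p$ | $\{\ell,u,z\}$ |
| in the tail of $q$ | $\{h,u\}$ |
| in the other tail below $\ell$ | $\{\ell\}$ |
| in the other tail below $h$ | $\{h\}$ |

If $\ell$ or $h$ is a leaf, then $p$ or $q$ does not exist. All quantities attached to a missing leg are taken to be $0$.

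**Cost.** Whether $W_\omega(e)$ is empty does not depend on $\omega$. Let $\mathrm{cost}(\mathcal C)$ be the total cost of the edges with $W_\omega(e)\neq\emptyset$. These edges contain the routes of all alive links, so they yield a Steiner tree in $G$ of cost at most $\mathrm{cost}(\mathcal C)$. They include all legs, so

$$\tfrac{95}{96}\,\mathrm{cost}(\mathcal C)\le\Phi(\mathcal C)\le H(n)\,\mathrm{cost}(\mathcal C).\tag{3}$$

### 3.3 The potential of a new component

A *fresh component* is a component with all nodes alive, equipped with disjoint gadgets and with pointers on its non-free nodes. Its potential is given by (2).

**Lemma 5.** Every $Q\subseteq R$ with $|Q|\ge2$ has a fresh component of potential at most $\alpha\,\mathrm{st}(Q)$.

*Proof.* Root a cheapest tree containing $Q$. Attach each terminal of $Q$ as a new leaf by a zero-cost edge, and delete branches without such leaves. Split vertices with more than two children using zero-cost edges, and suppress vertices with one child. This gives a component on $Q$ of cost at most $\mathrm{st}(Q)$.

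Choose all pointers independently and uniformly. Independently, give the root colour $0$, $1$ or $2$ with probabilities $\frac12,\frac14,\frac14$. Colour the remaining vertices from the top down:

- at a node of colour $0$, the child pointed to gets colour $0$ and the other child gets colour $1$;
- both children of a node of colour $1$ get colour $2$;
- both children of a node of colour $2$ get colour $0$.

For every non-root node $u$ of colour $1$, form the gadget consisting of its parent, $u$, and its children that are nodes. The parent has colour $0$ and points away from $u$, and these gadgets are disjoint. Now forget the pointers of the free nodes.

Pointers at nodes of colour $1$ or $2$ do not influence the colouring. So, given the fresh component, the forgotten pointers form a uniform completion. The expected potential is therefore

$$\sum_ec(e)\Big(\mathbb E\,H(|W(e)|)-\tfrac1{96}\Pr[e\text{ is a leg}]\Big),$$

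where $W$ is computed from independent uniform pointers.

Suppose the upper end of $e$ has depth $j$, the root having depth $0$. Then $|W(e)|\le j+1$, and $\Pr[|W(e)|\ge i]=2^{1-i}$ for $1\le i\le j+1$. As in [BGRS],

$$\mathbb E\,H(|W(e)|)=\sum_{i=1}^{j+1}\frac{2^{1-i}}i\le\ln4.$$

For $j\le1$ this is at most $5/4<\alpha$.

For $j\ge2$, the edge $e$ is a leg exactly when its upper end has colour $2$. Along any fixed downward path, the colours form a Markov chain with stationary distribution $(\frac12,\frac14,\frac14)$. So $e$ is a leg with probability $\frac14$, and its coefficient is at most $\ln4-\frac1{384}=\alpha$.

Some outcome is at least as good as the expectation. $\square$

## 4. Deleting links

To *fix* a gadget $\Gamma$ to version $\sigma$ means to make these pointers permanent and remove $\Gamma$ from the list of gadgets. Its nodes stay alive. Let $\Delta_\Gamma(\sigma)$ be the resulting increase in $\Phi$. By (2),

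$$\mathbb E_\sigma\,\Delta_\Gamma(\sigma)=L(\Gamma)/96.\tag{4}$$

Each edge depends on at most one gadget, so these increases add when several gadgets are fixed. A configuration is *stable* if $\Delta_\Gamma(\sigma)\ge0$ for all $\Gamma$ and $\sigma$.

For an alive node $v$, define its *share*

$$\mu_\omega(v)=\sum_{e:\,v\in W_\omega(e)}\frac{c(e)}{|W_\omega(e)|}.$$

The shares sum to $\mathrm{cost}(\mathcal C)$. For $v$ in a block $\Gamma$, put $\bar\mu_\sigma(v)=\mathbb E[\mu_\omega(v)\mid\omega_\Gamma=\sigma]$. For a set of nodes, $\mu_\omega$ and $\bar\mu_\sigma$ denote the sum over the set.

For a leg $s$, define the following sums over the edges $e$ of its tail:

$$M_s=\sum_e\frac{c(e)}{m_e+2},\qquad N_s=\sum_e\frac{c(e)}{m_e+3},\qquad P_s=M_s-N_s=\sum_ec(e)\,\delta_e.$$

Here $\delta_e=\frac1{(m_e+2)(m_e+3)}$. The leg itself has $\delta_s=\frac16$, so $P_s\ge c(s)/6$.

### 4.1 Keeping and flipping

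An *action* of a gadget in version $\sigma$ consists of a set $B\subseteq\Gamma$ of nodes to delete and a final version $\tau$. There are two kinds of action, each with a *correction* $\eta$.

**Keep.** Here $\tau=\sigma$, the set $B$ is arbitrary, and

$$\eta=P_p\,\mathbf 1\big[\,|B\cap\{\ell,u,z\}|\ge2\,\big]+\big(P_q+c(q)/6\big)\,\mathbf 1[h,u\in B].$$

**Flip.** Here $\tau=\bar\sigma$. This is allowed only if $\ell\in B$ and $u,z\notin B$, and

$$\eta=P_p-P_q+\big(c(q)/6\big)\,\mathbf 1[h\notin B].$$

A flip changes only the link of $z$, moving one of its ends from $t(\ell)$ to $t(h)$. These two terminals are joined by the link of $u$, which is not deleted. So for either kind of action,

$$J_\sigma-B\ \text{ and }\ J_\tau-B\ \text{ induce the same partition of }X_\Gamma.\tag{5}$$

An action of a singleton either deletes its node or does not, and has $\eta=0$.

**Lemma 6.** Fix a completion $\omega$ and an action for every block. Let $B^*$ be the set of all deleted nodes, and let $\omega^+$ be the completion formed by the final versions. Then

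$$\sum_ec(e)\Big(H(|W_{\omega^+}(e)|)-H(|W_{\omega^+}(e)\setminus B^*|)\Big)\ \ge\ \mu_\omega(B^*)+\sum_\Gamma\eta_\Gamma.$$

*Proof.* Write $D(\nu,j)=H(\nu)-H(\nu-j)$. Comparing terms gives $D(\nu,j)\ge j/\nu$, and also

$$D(\nu,j)\ge\frac j\nu+\frac1{\nu(\nu-1)}\qquad(2\le j\le\nu),\tag{6}$$

$$D(\nu,j)\ge\frac j{\nu+1}+\frac1{\nu(\nu+1)},\qquad D(\nu+1,j)\ge\frac j\nu-\frac1{\nu(\nu+1)}\qquad(1\le j\le \nu).\tag{7}$$

Take an edge $e$ with $W_\omega(e)\ne\emptyset$, and let $j=|W_\omega(e)\cap B^*|$. By the table, a flip changes a witness set only by adding or removing the head of the flipped gadget, which is not deleted. So the coefficient of $c(e)$ on the left is $D(|W_{\omega^+}(e)|,j)$. Its coefficient in $\mu_\omega(B^*)$ is $j/|W_\omega(e)|$. Call the difference the *surplus* of $e$. It is nonnegative whenever the witness set is unchanged.

*Suppose a gadget keeps its version.* If two of $\ell,u,z$ are deleted, (6) gives surplus at least $\delta_e$ on the tail of $p$. If $h$ and $u$ are deleted, (6) gives surplus at least $\frac1{(m_e+1)(m_e+2)}\ge\delta_e$ on the tail of $q$. On $q$ itself this bound is $\frac12\ge\delta_q+\frac16$.

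*Suppose a gadget flips.* The edges $u\ell$ and $uh$ have $j=0$, so their surplus is $0$. On the tail of $p$, the size of the witness set falls from $m_e+3$ to $m_e+2$, and $j\ge1$. By (7), the surplus there is at least $\delta_e$.

On the tail of $q$, the size rises from $m_e+2$ to $m_e+3$. By (7), the surplus is at least $-\delta_e$, and it is $0$ if $j=0$. If $h\notin B$, then $j=0$ for the leg $q$.

In both cases, the cost-weighted surplus of the edges controlled by $\Gamma$ is at least $\eta_\Gamma$. $\square$

### 4.2 The gadget inequality

Consider a gadget $\Gamma$, and write $\Delta$ for $\Delta_\Gamma$. For each version $\sigma$, put

$$\gamma_\sigma=P_p-P_q+c(q)/6,\qquad\text{so that }\gamma_\sigma\le P_p.$$

Give the links of $J_\sigma$ the weights

$$w_\sigma(v)=\begin{cases}\bar\mu_\sigma(v)-\Delta(\sigma)&\text{if }v\ne\ell,\\ \bar\mu_\sigma(v)-\Delta(\bar\sigma)+\gamma_\sigma&\text{if }v=\ell.\end{cases}$$

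Let $\bar g_\Gamma=\mathbb E_\sigma\,g_{J_\sigma,w_\sigma}$.

**Lemma 7.** In a stable configuration, every gadget $\Gamma$ has the following properties.

(a) $\bar g_\Gamma(X_\Gamma)\ge\mathbb E_\omega\,\mu_\omega(\Gamma)$.

(b) Let $S\subseteq X_\Gamma$ with $|S|\ge2$. For each version $\sigma$ one can choose an action $(B_\sigma,\tau_\sigma)$, with correction $\eta_\sigma$, such that $B_\sigma$ separates $S$ in $J_{\tau_\sigma}$ and

$$\mathbb E_\sigma\big[\bar\mu_\sigma(B_\sigma)+\eta_\sigma-\Delta(\tau_\sigma)\big]\ge\bar g_\Gamma(S).$$

*Proof of (a).* By stability,

$$w_\sigma(J_\sigma)\ge\bar\mu_\sigma(\Gamma)-3\Delta(\sigma)-\Delta(\bar\sigma)+\gamma_\sigma.$$

This also holds when $\ell$ is a leaf, because then $\gamma_\sigma\le0$.

The map $\sigma\mapsto\bar\sigma$ exchanges $p$ and $q$, so $\mathbb EP_p=\mathbb EP_q$. Each leg equals $q$ with probability $\frac14$. Hence $\mathbb E\gamma_\sigma=L(\Gamma)/24$, which equals $4\,\mathbb E\Delta(\sigma)$ by (4). Taking expectations proves (a).

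*Proof of (b).* For each $\sigma$, let $B=B_\sigma$ attain $g_{J_\sigma,w_\sigma}(S)$. By (5), it also separates $S$ after any allowed action. Define the *excess* of an action by

$$\xi(\sigma)=\bar\mu_\sigma(B)+\eta_\sigma-\Delta(\tau_\sigma)-w_\sigma(B).$$

We must choose the actions so that $\sum_\sigma\xi(\sigma)\ge0$. The set $B$ is nonempty, so each version has one of four types.

1. **$\ell\notin B$.** Keep. Then $\xi=\eta_\sigma+(|B|-1)\Delta(\sigma)\ge0$.
2. **$B=\{\ell\}$.** Flip. Then $\eta_\sigma=\gamma_\sigma$ and $\xi=0$.
3. **$\ell\in B$ and $B$ meets $\{u,z\}$.** Keep. Then $\eta_\sigma\ge P_p\ge\gamma_\sigma$, so
$$\xi=\eta_\sigma-\gamma_\sigma+(|B|-2)\Delta(\sigma)+\Delta(\bar\sigma)\ge0.$$
4. **$B=\{\ell,h\}$.** We call this version *bad*. Both actions are allowed, and they give
$$\text{keep: }\ \xi=\Delta(\bar\sigma)-\gamma_\sigma\ge-P_p,\qquad\quad\text{flip: }\ \xi=\Delta(\sigma)-c(q)/6.\tag{8}$$

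If no version is bad, we are done. Otherwise $\Gamma$ has four nodes and $|S|=3$.

Name the legs as in the figure, with $a,a'$ below $v_1$ and $b,b'$ below $v_2$. Use the same letters for the terminals at the ends of their tails, and put $r=t(z)$. A version is determined by its pair $(p;q)$. Writing $p^*,q^*$ for the sibling legs of $p,q$, its tree $J_\sigma$ has the links

$$z:\{r,p\},\qquad u:\{p,q\},\qquad \ell:\{p,p^*\},\qquad h:\{q,q^*\}.$$

The terminals $r,p^*,q^*$ are leaves of $J_\sigma$. The link at such a leaf can belong to $B$ only if the leaf belongs to $S$. Since some version is bad, $S$ meets both $\{a,a'\}$ and $\{b,b'\}$. Up to renaming, there are two cases.

**Case A: $S=\{a,b,b'\}$.** For each $s\in\{b,b'\}$, consider the four versions in which $v_2$ points along $s$.

- In $(a;s)$, the leaves $r$ and $a'$ are not in $S$, so $B=\{u,h\}$. This is type 1, and $\xi\ge P_s+c(s)/6$.
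- In $(s;a)$, likewise $B=\{u,\ell\}$. This is type 3, and $\xi\ge0$.
- If $(s;a')$ is bad, keep. Whether or not it is bad, $\xi\ge-P_s$.
- If $(a';s)$ is bad, flip. Whether or not it is bad, $\xi\ge-c(s)/6$.

These four excesses have a nonnegative sum, and the two choices of $s$ cover all eight versions.

**Case B: $S=\{r,a,b\}$.** Only $(b';a')$ and $(a';b')$ can be bad. Flip in each bad version.

Suppose $(b';a')$ is bad, and consider three versions.

- In $(b';a')$, (8) gives $\xi\ge\Delta(b';a')-P_{a'}$.
- In $(b;a')$, we have $\ell\notin B$ because $b'\notin S$. This is type 1, and $\xi\ge\Delta(b;a')$.
- In $(a;b)$, we have $B=\{u,z\}$ because $a',b'\notin S$. This is type 1, and $\xi=P_a+\Delta(a;b)$.

By the table in Section 3.2, there is a constant $\kappa$, independent of the version, such that

$$\Delta(p;q)=\kappa+M_p+N_p+M_q+\tfrac12c(u\ell).$$

Consequently

$$\begin{aligned}&[\Delta(b';a')-\Delta(b';a)]+[\Delta(b;a')-\Delta(b;a)]+[\Delta(a;b)-\Delta(a';b)]\\&\qquad=2(M_{a'}-M_a)+(M_a+N_a-M_{a'}-N_{a'})\\&\qquad=P_{a'}-P_a.\end{aligned}$$

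Stability now gives

$$\Delta(b';a')+\Delta(b;a')+\Delta(a;b)\ge P_{a'}-P_a.$$

So the three excesses have a nonnegative sum.

If $(a';b')$ is bad, the symmetric argument applies to $(a';b')$, $(a;b')$ and $(b;a)$. This triple is disjoint from the first. Every version that is not bad has nonnegative excess, so $\sum_\sigma\xi(\sigma)\ge0$. $\square$

## 5. The algorithm

For $Q\subseteq R$ with $|Q|\ge2$, a *$Q$-move* has three steps.

1. Fix at most $\rho(Q)$ gadgets, to any versions.
2. Remove from the alive set exactly $\rho(Q)$ nodes, none of them in a remaining gadget.
3. Add a fresh component on $Q$ of minimum potential.

The move is allowed if the result is a configuration. Components with no alive node are discarded.

**Proposition 8.** Let $\mathcal C$ be stable. For each $Q$ there is a $Q$-move, with result $\mathcal C_Q$, such that for every $x\in\mathcal P$,

$$\sum_Qx_Q\big(\Phi(\mathcal C)-\Phi(\mathcal C_Q)\big)\ \ge\ \mathrm{cost}(\mathcal C)-\alpha\sum_Qx_Q\,\mathrm{st}(Q).$$

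*Proof.* Give each gadget the weighted trees of Section 4.2. Give the link of each singleton $v$ the weight $\mathbb E_\omega\mu_\omega(v)$. Apply Lemma 4 to the hypertree of blocks, obtaining sets $S_\Gamma(Q)$. These sets do not depend on any completion.

Fix $Q$, and call a block *touched* if $|S_\Gamma(Q)|\ge2$. Draw a uniform completion $\omega$ and choose actions as follows.

- A touched gadget takes the action given by Lemma 7(b) for $S_\Gamma(Q)$ and version $\omega_\Gamma$.
- A touched singleton deletes its node.
- An untouched block deletes nothing and keeps its version, so its correction is $0$.

Fix the touched gadgets to their final versions, and leave the untouched gadgets undecided. Then remove the deleted nodes from the alive set and add the fresh component on $Q$. By Lemma 4(a) and (b), this is an allowed $Q$-move for every $\omega$.

We bound the expected change in potential in each step.

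1. Fixing raises $\Phi$ by $\sum\Delta_\Gamma(\tau_\Gamma)$, summed over the touched gadgets.
2. Given the versions of the touched gadgets, those of the untouched gadgets are still uniform. So the expected decrease from the deletions is the expectation of the left side of Lemma 6.
3. The fresh component adds at most $\alpha\,\mathrm{st}(Q)$, by Lemma 5.

The set $B_\Gamma$ deleted in block $\Gamma$ depends only on $\omega_\Gamma$. Hence $\mathbb E\,\mu_\omega(B_\Gamma)=\mathbb E\,\bar\mu_{\omega_\Gamma}(B_\Gamma)$. Put $\Delta_\Gamma=0$ for singletons. By Lemma 6, the expected decrease in $\Phi$ is at least

$$\sum_{\Gamma\text{ touched}}\mathbb E\big[\bar\mu_{\omega_\Gamma}(B_\Gamma)+\eta_\Gamma-\Delta_\Gamma(\tau_\Gamma)\big]-\alpha\,\mathrm{st}(Q).$$

Each summand is at least $\bar g_\Gamma(S_\Gamma(Q))$: by Lemma 7(b) for gadgets, and by definition for singletons. Untouched blocks have $\bar g_\Gamma(S_\Gamma(Q))=0$. So some outcome $\mathcal C_Q$ satisfies

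$$\Phi(\mathcal C)-\Phi(\mathcal C_Q)\ge\sum_\Gamma\bar g_\Gamma(S_\Gamma(Q))-\alpha\,\mathrm{st}(Q).$$

Multiply by $x_Q$ and sum over $Q$. The claim follows because, by Lemmas 4(c) and 7(a),

$$\sum_Qx_Q\sum_\Gamma\bar g_\Gamma(S_\Gamma(Q))\ge\sum_\Gamma\bar g_\Gamma(X_\Gamma)\ge\mathbb E_\omega\sum_v\mu_\omega(v)=\mathrm{cost}(\mathcal C).\qquad\square$$

To restrict attention to small sets $Q$, we use the following result.

**Theorem (Borchers and Du [BD]).** Let $k\ge2$. Every terminal set $Q$ has subsets $Q_1,\dots,Q_m$ of size at most $k$ that form a connected hypergraph on $Q$ and satisfy

$$\sum_j\mathrm{st}(Q_j)\le\Big(1+\frac1{\lfloor\log_2k\rfloor}\Big)\mathrm{st}(Q).$$

### Proof of Theorem 1

Fix $\beta\in(0,1)$ and put $k=2^{\lceil1/\beta\rceil}$. We may assume $\mathrm{opt}>0$, since otherwise a minimum spanning tree on the terminals is optimal.

**Algorithm.**

1. Compute a minimum spanning tree on $R$ under shortest-path distances. Make each of its edges a two-leaf component of the same cost. This is a configuration with $\Phi=\mathrm{cost}\le2\,\mathrm{opt}$.
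2. While some $\Delta_\Gamma(\sigma)$ is negative, fix $\Gamma$ to $\sigma$.
3. If some $Q$-move with $|Q|\le k$ lowers $\Phi$ by more than $\beta\,\mathrm{cost}(\mathcal C)/n$, perform it and return to step 2.
4. Otherwise output the Steiner tree given by $\mathcal C$.

**Running time.** A configuration has $n-1$ alive nodes. It therefore has fewer than $n$ gadgets and fewer than $n$ components, each with at most $k$ leaves. The potential can be computed edge by edge, averaging over at most eight versions per edge.

Fresh components of minimum potential, and all candidate moves, can be enumerated in time $|V(G)|^{O(k)}$. To test whether a move is allowed, it suffices to check one completion, because all versions of a gadget are spanning trees on the same set.

Step 2 lowers $\Phi$, and each of its iterations removes a gadget. By (3), each move multiplies $\Phi$ by at most $1-\beta/(nH(n))$, and $\Phi\ge\frac{95}{96}\mathrm{opt}$ throughout. So there are $O(\beta^{-1}n\log n)$ moves.

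**A fractional solution on small sets.** Take an optimal $x^*\in\mathcal P$, and apply the Borchers–Du theorem to each $Q$ in its support. Order the sets $Q_j$ so that each one after the first meets the union of its predecessors. In each such set, keep only the new elements and one old element. Discard sets of size one. This does not increase the cost, and it makes $(Q_j)$ a hypertree on $Q$. Hence

$$\sum_j\rho(Q_j\cap A)\le\rho(Q\cap A)\quad\text{for all }A\subseteq R,$$

with equality for $A=R$. Replace each $Q$ by its sets $Q_j$, each with weight $x^*_Q$. This gives a vector $x\in\mathcal P$, supported on sets of size at most $k$, with

$$\sum_Qx_Q\,\mathrm{st}(Q)\le(1+\beta)\,\mathrm{LP}.$$

**Approximation guarantee.** The final configuration $\mathcal C$ is stable, and no move considered in step 3 lowers $\Phi$ by more than $\beta\,\mathrm{cost}(\mathcal C)/n$. Also $\sum_Qx_Q\le\sum_Qx_Q\rho(Q)<n$. Proposition 8 gives

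$$\mathrm{cost}(\mathcal C)-\alpha(1+\beta)\,\mathrm{LP}\le\beta\,\mathrm{cost}(\mathcal C).$$

The output therefore costs at most $\alpha\,\frac{1+\beta}{1-\beta}\,\mathrm{LP}$. Choosing $\beta$ small enough proves part 1, and letting $\beta\to0$ proves part 2. $\blacksquare$
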